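\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\def\ZZ{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\kA{\mathcal{A}}
\def\kB{\mathcal{B}}
\def\kC{\mathcal{C}}
\def\kM{\mathcal{M}}
\def\kV{\mathcal{V}}
\def\Dol{\mathrm{Dol}}
\def\RG{\mathrm{R}\Gamma}
\def\ov{\overline}

\newtheorem{thm}{\bf{Theorem}}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
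\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Abelianization at Infinity and Geometric $P=W$]{Abelianization at Infinity and the Geometric $P=W$ Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric $P=W$ conjecture of Katzarkov, Noll, Pandit and Simpson for the generic $\GL_n$-character varieties with at least one regular local monodromy, in every rank and every genus. For all generic character varieties, and for those of closed curves, we show that the Hitchin map at infinity factors up to homotopy through the dual boundary complex. The proof splits a degenerating local system into rank one pieces over a non-archimedean field and then computes a degree on the Picard group of the spectral cover.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

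\subsection{} Non-abelian Hodge theory identifies a character variety $M$ of a curve with a moduli space of Higgs bundles. The identification is not algebraic, and each side describes the neighbourhood of infinity in its own way. Let $d=\dim_\C M$. On the Higgs side the Hitchin map gives a map $u$ from this neighbourhood to the sphere at infinity $S$ of the Hitchin base. On the other side a normal crossings compactification gives a map $v$ to the dual complex $D$ of its boundary.

\begin{conj}[geometric $P=W$, \cite{KNPS,Si4}]\label{Conj}
There is a homotopy equivalence $\varphi:D\to S$ such that $u$ and $\varphi\circ v$ are homotopic near infinity.
\end{conj}

In particular $D$ should have the homotopy type of the sphere $S^{d-1}$. This consequence involves neither Higgs bundles nor harmonic metrics, and is known as the weak form of the conjecture.

\subsection{} Conjecture~\ref{Conj} was proposed as a geometric counterpart of the $P=W$ conjecture of de Cataldo, Hausel and Migliorini~\cite{dCHM}. The latter was proved for $\GL_n$ in \cite{MS,HMMS}; see \cite{Su2} for other groups. Much less is known about the geometric statement.

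\vspace{0.1in}

Simpson~\cite{Si4} proved the weak form in rank two on the punctured sphere. Mellit's curious Lefschetz theorem~\cite{Me} implies that $D$ is a rational homology sphere for every generic character variety. Su~\cite{Su1} refined Mellit's cell decomposition and proved the weak form for the \emph{very generic} ones, which are those having a local monodromy with distinct eigenvalues.

\vspace{0.1in}

The full conjecture was established in the Painlev\'e cases by Szab\'o and N\'emethi--Szab\'o \cite{Sz,NS}, and in rank one and for closed curves of genus one by Mauri, Mazzon and Stevenson~\cite{MMS}. The closest work to ours is the recent paper of Huang and Su~\cite{HS} on rank two. Apart from the closed curves of genus one, we know of no earlier result that compares $u$ and $v$ in arbitrary rank.

\subsection{} Our results are the following. The terms are defined in Sections~\ref{S:notations} and~\ref{S:two maps}.

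\begin{thm}[see Theorem~\ref{T:PW}]
The geometric $P=W$ conjecture holds for every very generic $\GL_n$-character variety, for all ranks, genera and numbers of punctures.
\end{thm}

The part of the conjecture which involves harmonic metrics holds more generally.

\begin{thm}[see Theorems~\ref{T:factor} and~\ref{T:degree}]\quad
\begin{enumerate}
\item Let $M$ be a generic character variety, or the $\GL_n$- or $\SL_n$-character variety of a closed curve of genus at least two. Then there is a continuous map $\varphi:D\to S$ such that $u$ and $\varphi\circ v$ are homotopic near infinity.
\item Let $M$ be the smooth twisted character variety of such a closed curve, or a generic character variety of indivisible type. Then $\varphi$ is an isomorphism on rational homology and on $H_{d-1}(-,\ZZ)$. Hence the conjecture for $M$ is equivalent to its weak form.
\end{enumerate}
\end{thm}

\begin{rem}
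We prove no new case of the weak form, and the first theorem uses Su's result. Outside the very generic case we therefore stop short of the full conjecture.
\end{rem}

\subsection{} The plan of the proof resembles Fratila's description of the cusp eigenforms on an elliptic curve~\cite{Fr}. There, an irreducible local system of rank $n$ splits into $n$ characters on the geometric fundamental group. These characters live on a cover of degree $n$. They give the local eigenvalues which identify the eigenform, and the remaining constants are computed on the Picard group of the cover.

We use a similar splitting but no theorem of~\cite{Fr}. Our fundamental groups are not abelian, so the splitting has to come from elsewhere. We find it at infinity. A sequence leaving every compact subset of $M$ has a limit over a non-archimedean field. Its harmonic metrics converge to a family of norms which splits locally into $n$ lines, and the growth rates of these lines are the sheets of the limiting spectral cover. We show that this cover depends only on the absolute values of the polynomials in the traces. These values can be read on the dual complex, which gives $\varphi$. The degree of $\varphi$ is then computed on the Picard group of a spectral cover. It is $\pm1$ because the theta polarization is principal.

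\vspace{0.1in}

Several ingredients have earlier sources. Limits of representations over valued fields go back to Morgan and Shalen~\cite{MoS}, and we use them in the form of Parreau~\cite{Pa}. Their relation to dual complexes is as in Boucksom--Jonsson~\cite{BJ}, and their relation to Higgs bundles in rank two is due to Daskalopoulos, Dostoglou and Wentworth~\cite{DDW}. The link between spectral covers and harmonic maps to buildings~\cite{GS} is the theme of~\cite{KNPS}; see \cite{DM} for uniqueness results over local fields. Proposition~\ref{P:splitting} is a weak form of the asymptotic estimates of Mochizuki~\cite{Mo} and Sagman--Smillie~\cite{SS}. We prove it directly, for arbitrary and possibly non-reduced limiting covers. Hitchin fibres were compared with the tori at the corners of a compactification in~\cite{MMS}.

\subsection{} Section~\ref{S:notations} fixes the notations and recalls non-abelian Hodge theory. Section~\ref{S:two maps} defines $u$ and $v$, and Section~\ref{S:main} states the results. In Section~\ref{S:norms} we study harmonic norms over a valued field, and in Section~\ref{S:abelianization} we obtain them as limits of harmonic metrics. Section~\ref{S:computations} contains the computations needed for the degree. The proofs are completed in Section~\ref{S:proofs}. Two lemmas of linear algebra are left to the Appendix.

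\section{Notations and Simpson's theorem}\label{S:notations}

In this section we introduce the character varieties and collect what we need about harmonic metrics.

\subsection{} Let $X$ be a compact Riemann surface of genus $g$ and $P=p_1+\dots+p_k$ a reduced divisor. Put $X^\circ=X-P$ and $\pi=\pi_1(X^\circ)$, and let $\widetilde X$ be the universal cover of $X^\circ$. The letter $M$ denotes a variety of one of the following two kinds.

\vspace{0.1in}

(A) \emph{Generic character varieties.} Here $k\ge1$ and we fix semisimple conjugacy classes $\kC_1,\dots,\kC_k$ in $\GL_n(\C)$. We assume that the product of all their eigenvalues is $1$, and that for $0<r<n$ no product of $r$ eigenvalues from each class is $1$. The variety $M$ parametrizes the representations of $\pi$ with local monodromy in $\kC_j$ at $p_j$. Let $m_{ji}$ be the multiplicities of the eigenvalues of $\kC_j$. If $M$ is not empty, it is smooth, affine and connected \cite{HLRV}, of dimension
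\[
d=n^2(2g-2+k)-\sum_{j,i}m_{ji}^2+2.
\]
We assume that $M\ne\emptyset$ and $d>0$. We call $M$
\begin{itemize}
\item \emph{indivisible} if the greatest common divisor of all the $m_{ji}$ is $1$;
\item \emph{very generic} if some $\kC_j$ has $n$ distinct eigenvalues;
\item \emph{twisted} if $g\ge2$, $k=1$ and $\kC_1$ is a scalar, necessarily a primitive $n$-th root of unity.
\end{itemize}
A very generic variety is indivisible.

\vspace{0.1in}

(B) \emph{Character varieties of closed curves.} Here $k=0$, $g\ge2$ and $M=\Hom(\pi,G)/\!/G$ with $G=\GL_n$ or $\SL_n$. Its points are the semisimple representations.

\vspace{0.1in}

In both cases $\C[M]$ is generated by the trace functions $\rho\mapsto\tr\rho(\gamma)$. We fix trace functions $f_1,\dots,f_l$ which generate it and set
\[
R:=\log\max(1,|f_1|,\dots,|f_l|).
\]
This is a proper function on $M$.

\subsection{} A hermitian metric $h$ on a flat bundle $(\kV,\nabla)$ gives a decomposition $\nabla=\nabla_h+\theta+\theta^\dagger$, with $\nabla_h$ unitary and $\theta$ of type $(1,0)$. The metric is \emph{harmonic} if $\theta$ is holomorphic for $\nabla_h$. In a flat frame this says that $h$ is a harmonic map to $\GL_n(\C)/\mathrm U(n)$. The norm of its differential is a constant multiple of $|\theta|_h$.

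\begin{thm}[\cite{Si1,Si2,Si3,BB}]\label{T:NAH}
Every $\rho\in M$ has a harmonic metric, tame and with trivial filtrations at $P$. The associated Higgs bundles define a homeomorphism $M\simeq M_\Dol$, where $M_\Dol$ is the following moduli space.

In case \textup{(B)} it parametrizes the polystable $G$-Higgs bundles of degree $0$.

In case \textup{(A)} it parametrizes the stable parabolic Higgs bundles $(E,\theta:E\to E\otimes K_X(P))$ of a fixed degree. The fibre $E_{p_j}$ has a flag with quotients $\Gr_{ji}$ of dimensions $m_{ji}$. The residue of $\theta$ preserves the flag and acts on $\Gr_{ji}$ by a scalar $\xi_{ji}$. The weights and the $\xi_{ji}$ depend only on the classes $\kC_j$, and semistability implies stability.
\end{thm}

In the twisted case $\theta$ has no pole, and $M_\Dol$ is the moduli space of stable Higgs bundles of a degree prime to $n$. We identify $M$ and $M_\Dol$ as topological spaces.

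\subsection{} Put $\kB_i=H^0(X,K_X(P)^{\otimes i})$ and $\kB=\bigoplus_{i=1}^n\kB_i$. We view $b\in\kB$ as the polynomial $y^n+b_1y^{n-1}+\dots+b_n$. We fix hermitian norms on the $\kB_i$ and write
\[
t\cdot b:=(t^ib_i)_i,\qquad |b|:=\max_i\|b_i\|^{1/i}.
\]
The characteristic polynomial of $\theta$ defines the Hitchin map $\beta:M\to\kB$. It is continuous and proper \cite{Si3,Yo}. The value of $\beta(\rho)$ at $p_j$ is the characteristic polynomial of the residue, so it does not depend on $\rho$.

\begin{lemma}[\cite{Si2} Lemma 2.7, \cite{Mo} Proposition 2.1]
Consider a harmonic bundle of rank $n$ on the unit disc, with $\theta=f\,dz$. If the eigenvalues of $f$ are bounded by $L$, then $|f|_h\le C_n(1+L)$ for $|z|\le1/2$, where $C_n$ depends only on $n$.
\end{lemma}

Hence on every compact subset of $X^\circ$ there is a constant $C$, independent of $\rho$, such that
\begin{equation}\label{E:Simpson}
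|\theta|_h\le C(1+|\beta(\rho)|).
\end{equation}
A flat section $w$ satisfies $\nabla_hw=-(\theta+\theta^\dagger)w$. Integrating along the loops which define $f_1,\dots,f_l$ we get, with another constant,
\begin{equation}\label{E:R upper}
R(\rho)\le C(1+|\beta(\rho)|).
\end{equation}

\section{The dual boundary complex and the Hitchin sphere}\label{S:two maps}

We now define the two maps of Conjecture~\ref{Conj} and recall what is known about $D$.

\subsection{} In case (A) put $Y=M$. In case (B) let $Y\to M$ be a projective resolution which is an isomorphism over the smooth locus. Functions on $M$ are viewed as functions on $Y$. ``Near infinity'' means outside a sufficiently large compact subset of $Y$.

Let $\kA\subseteq\kB$ be the affine span of $\beta(M)$. In case (B) and in the twisted case it is the usual Hitchin base. For the indivisible case see Proposition~\ref{P:indivisible}. Fix $b^0\in\kA$ and let $S$ be the unit sphere of the vector space $\kA-b^0$. Near infinity we define
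\[
u:=\frac{\beta-b^0}{\|\beta-b^0\|}\in S.
\]

\subsection{}\label{ss:dual complex} A \emph{good compactification} is a smooth projective variety $\ov Y\supset Y$ whose boundary is a simple normal crossings divisor $\bigcup_i\Delta_i$, with all intersections of the $\Delta_i$ connected or empty. Its dual complex $D$ has a simplex for each set of components with non-empty intersection.

Choose neighbourhoods of the $\Delta_i$ so small that some of them meet only if the corresponding divisors do. Let $\tau_i\ge0$ be a continuous function on $\ov Y-\Delta_i$, supported in the $i$-th neighbourhood, such that $\tau_i+\log|z_i|$ is locally bounded when $z_i$ is a local equation of $\Delta_i$. Near infinity we define, in barycentric coordinates,
\[
v:=\Big(\tau_i\Big/\sum_j\tau_j\Big)_i\in D.
\]
The homotopy class of $v$ does not depend on the $\tau_i$. The image of every neighbourhood of infinity is dense in $D$.

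If a good compactification $\ov Y'$ dominates $\ov Y$, the multiplicities in the pullbacks of the $\Delta_i$ define a map $r:D'\to D$. It is a homotopy equivalence \cite{Th,Pay}. The distance between $v$ and $r\circ v'$ tends to $0$ at infinity, so these maps are homotopic there. Thus it suffices to construct $\varphi$ for one good compactification.

\begin{lemma}\label{L:log max}
Let $g_1,\dots,g_s$ be regular functions on $Y$ such that $(1:g_1:\dots:g_s)$ extends to a morphism $\ov Y\to\PP^s$. Then there are integers $a_i\ge0$ with
\[
\log\max(1,|g_1|,\dots,|g_s|)=\sum_ia_i\tau_i+O(1).
\]
\end{lemma}
\begin{proof}
Let $\sum a_i\Delta_i$ be the pullback of the hyperplane at infinity. Near any point of $\ov Y$, the functions $1,g_1,\dots,g_s$ multiplied by $\prod z_i^{a_i}$ are regular and have no common zero.
\end{proof}

By resolution of singularities, the hypothesis can be achieved for finitely many tuples at once.

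\begin{thm}\label{T:known} Let $M$ be a generic character variety.
\begin{enumerate}
\item \textup{(Mellit \cite{Me})} The complex $D$ has the rational homology of $S^{d-1}$.
\item \textup{(Su \cite{Su1})} If $M$ is very generic, $D$ is homotopy equivalent to $S^{d-1}$.
\end{enumerate}
\end{thm}

Statement (1) is the extreme case $\Gr^W_0H^j(M)\simeq\Gr^W_{2d}H^{j+d}(M)$ of the curious Lefschetz theorem, since $\Gr^W_{2d}H^{2d-i}(M,\Q)\simeq\widetilde H_{i-1}(D,\Q)$ by~\cite{Pay}.

\section{The main results}\label{S:main}

\subsection{} The first result holds for all the varieties of Section~\ref{S:notations}.

\begin{thm}\label{T:factor}
Let $M$ be of type \textup{(A)} or \textup{(B)}. For every good compactification of $Y$ there is a continuous map $\varphi:D\to S$ such that $u$ and $\varphi\circ v$ are homotopic near infinity. In case \textup{(B)} the map $\varphi$ has a right inverse up to homotopy.
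\end{thm}

The second one computes the degree of $\varphi$.

\begin{thm}\label{T:degree}
Let $M$ be indivisible or twisted. Then:
\begin{enumerate}
\item $\beta(M)=\kA$, and $S$ is a sphere of dimension $d-1$.
\item Every map $\varphi$ as in Theorem~\ref{T:factor} induces an isomorphism on $H_{d-1}(-,\ZZ)$ and on $H_*(-,\Q)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:weak}
If $M$ is indivisible or twisted, Conjecture~\ref{Conj} holds for $M$ if and only if $D$ is homotopy equivalent to $S^{d-1}$.
\end{cor}

\begin{thm}\label{T:PW}
Conjecture~\ref{Conj} holds for every very generic character variety.
\end{thm}

The proofs are in Section~\ref{S:proofs}.

\section{Harmonic norms and their spectra}\label{S:norms}

This section concerns the non-archimedean analogue of a harmonic metric. We show that its local eigenvalues depend only on the character of the representation.

\subsection{} A \emph{valued field} is a field $K\supset\Q$ with a real ultrametric absolute value which is trivial on $\Q$. We use two standard facts. Two valued extensions of a valued field embed over it in a common one. Every valued field has an algebraically closed and spherically complete extension, and over such a field every ultrametric norm on a finite dimensional space has an orthogonal basis.

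\begin{defin}\label{D:harmonic norm}
Let $V$ be a representation of $\pi$ of dimension $n$ over a valued field. A \emph{harmonic norm} on $V$ consists of a finite set $Z\subset X$ containing $P$ and of norms $\|\cdot\|_x$ on $V$, for $x\in\widetilde X$ not above $Z$, with the following properties.
\begin{enumerate}
\item $\|\gamma w\|_{\gamma x}=\|w\|_x$ for $\gamma\in\pi$.
\item Locally in $x$ there are a basis $e_1,\dots,e_n$ of $V$ and real harmonic functions $\psi_1,\dots,\psi_n$ such that
\[
\Big\|\sum_ac_ae_a\Big\|_x=\max_a|c_a|\exp\psi_a(x).
\]
\item There is $\eta>0$ such that $|d\psi_a|=O(|z|^{\eta-1})$ near each point of $Z$, where $z$ is a coordinate centred at this point.
\end{enumerate}
A basis as in (2) is a \emph{splitting basis}. The \emph{spectrum} of the norm is the polynomial $\prod_a(y+\partial\psi_a)$.
\end{defin}

A basis $e'_a=\sum_cg_{ca}e_c$ is splitting, with functions $\psi'_a$, exactly when $|g_{ca}|\exp\psi_c\le\exp\psi'_a$ and the inverse matrix satisfies the analogous inequalities. It follows that the formula in (2) defines norms on the exterior powers of $V$, and on $V\otimes K'$ for a valued extension $K'$, which are independent of the splitting basis.

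By Lemma~\ref{L:elimination}, applied to two copies of the same norm, the spectrum does not depend on the splitting basis. So its coefficients are holomorphic differentials on $X-Z$. It is unchanged by extension of scalars. We compare spectra after enlarging $Z$ if necessary.

\begin{prop}\label{P:unique}
Two harmonic norms on the same representation have the same spectrum.
\end{prop}
\begin{proof}
Let $s_r(x)$ be the operator norm of the identity of $\Lambda^rV$, from the first norm at $x$ to the second. By (1), $\log s_r$ is a function on $X-Z$. By (2) it is locally a maximum of finitely many harmonic functions, so it is subharmonic. By (3) its gradient is $O(|z|^{\eta-1})$, so it is bounded near $Z$. It therefore extends to a subharmonic function on $X$ and is constant. Now apply Lemma~\ref{L:elimination}.
\end{proof}

\subsection{} The next lemma deals with reducible representations.

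\begin{lemma}\label{L:subquotient}
Let $V'\subset V$ be a subrepresentation. A harmonic norm on $V$ induces harmonic norms on $V'$ and $V/V'$, and its spectrum is the product of their spectra.
\end{lemma}
\begin{proof}
Let $r=\dim V'$, let $w$ generate $\Lambda^rV'$ and put $\sigma(x)=\log\|w\|_x$. In a splitting basis
\[
\sigma=\max_{|I|=r}\Big(\log|w_I|+\sum_{a\in I}\psi_a\Big),
\]
where the $w_I$ are the Pl\"ucker coordinates. The group $\pi$ changes $\sigma$ by additive constants. Hence $d\sigma$ descends to $X-Z$, and so does the Laplacian of $\sigma$, which is a positive measure. Pair this measure with a cut-off function which vanishes for $|z|\le\varepsilon$ and equals $1$ for $|z|\ge2\varepsilon$ around each point of $Z$. By (3) and integration by parts the result is $O(\varepsilon^\eta)$. So $\sigma$ is harmonic.

Choose $I$ which attains the maximum at a given point. By the maximum principle it attains it in a neighbourhood. The space $V'$ has a basis
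\[
e'_a=e_a+\sum_{c\notin I}g_{ca}e_c\quad(a\in I),\qquad g_{ca}=\pm w_{I-a+c}/w_I.
\]
The maximality of $I$ gives $|g_{ca}|\exp\psi_c\le\exp\psi_a$. Thus the $e'_a$ for $a\in I$ and the $e_c$ for $c\notin I$ form a splitting basis with the same functions. The lemma follows.
\end{proof}

\begin{cor}\label{C:character}\quad
\begin{enumerate}
\item Harmonic norms on two representations with the same character have the same spectrum.
\item If $|\tr(\gamma\,|\,V)|\le1$ for all $\gamma\in\pi$, every harmonic norm on $V$ has spectrum $y^n$.
\end{enumerate}
\end{cor}
\begin{proof}
In (1) the representations have the same composition factors, so the claim follows from Lemma~\ref{L:subquotient} and Proposition~\ref{P:unique}.

For (2) we may assume that the field is algebraically closed and spherically complete. By Newton's identities all eigenvalues of all $\gamma$ have absolute value at most $1$. So the hypothesis passes to the composition factors, and we may assume $V$ irreducible. By Burnside's theorem the image of $\pi$ contains a basis of $\End(V)$. Since the trace form is non-degenerate, this image is bounded. Then $w\mapsto\sup_\gamma\|\gamma w\|_x$, for any fixed $x$, is an invariant norm. It has an orthogonal basis, so it defines a constant harmonic norm, with spectrum $y^n$. We conclude by Proposition~\ref{P:unique}.
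\end{proof}

\section{Abelianization at infinity}\label{S:abelianization}

We show here that harmonic metrics with large Higgs field converge to a harmonic norm.

\subsection{} Let $(\kV_\nu,\nabla,h)$ be a sequence of harmonic bundles of rank $n$ on a disc. We assume that their Higgs fields are
\[
\theta_\nu=t_\nu f_\nu\,dz,\qquad t_\nu\to+\infty,\qquad |f_\nu|_h\le C.
\]
The symbol $o(\cdot)$ refers to $\nu\to\infty$. It is locally uniform in $z$, and uniform in the sections considered.

\begin{lemma}\label{L:normal}
We have $[f_\nu,f_\nu^\dagger]=o(1)$ and $\nabla_hf_\nu=o(t_\nu)$.
\end{lemma}
\begin{proof}
Suppose that this fails at points $z_\nu$ of a compact subset of the disc. Use the coordinate $\zeta=t_\nu(z-z_\nu)$ and a flat frame which is orthonormal at $z_\nu$. The metrics become harmonic maps to $\GL_n(\C)/\mathrm U(n)$, defined on discs which exhaust $\C$. They have a fixed value at $0$ and uniformly bounded differentials. By elliptic regularity a subsequence converges in $C^\infty_{\mathrm{loc}}$.

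The limit is a harmonic bundle on $\C$ with a bounded Higgs field $f\,d\zeta$. The Hitchin equation gives
\[
\partial_\zeta\partial_{\bar\zeta}|f|^2=|\nabla_{h,\partial_\zeta}f|^2+|[f,f^\dagger]|^2.
\]
A bounded subharmonic function on $\C$ is constant, so both terms on the right vanish. At $\zeta=0$ this contradicts the choice of the $z_\nu$.
\end{proof}

\begin{prop}\label{P:splitting}
Suppose that the characteristic polynomials of the $f_\nu$ converge locally uniformly to $\prod_{i=1}^m(y-\lambda_i(z))^{n_i}$, where the $\lambda_i$ are holomorphic and take distinct values at $z_0$. Put $\alpha_i=-2\re(\lambda_i\,dz)$. Then there are a disc $U$ around $z_0$ and, for large $\nu$, flat decompositions $\kV_\nu|_U=\bigoplus_iW_i$ such that:
\begin{enumerate}
\item $W_i$ has rank $n_i$, and the angles between distinct $W_i$ tend to $\pi/2$ uniformly on $U$;
\item every non-zero flat section $w$ of $W_i$ satisfies $d\log|w|_h=t_\nu\alpha_i+o(t_\nu)$ on $U$.
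\end{enumerate}
\end{prop}
\begin{proof}
We work near $z_0$ and drop the index $\nu$. Let $\Pi_i$ be the projector obtained by integrating the resolvent of $f$ on a small circle around $\lambda_i(z_0)$. The resolvent is bounded on this circle, because $f$ is bounded and its eigenvalues stay away from it. So $\Pi_i$ is bounded, and $\nabla_h\Pi_i=o(t)$ by Lemma~\ref{L:normal}. By the same lemma, any limit of values of $f$ in unitary frames is a normal matrix. Therefore
\[
\Pi_i-\Pi_i^\dagger=o(1),\qquad f-\sum_i\lambda_i\Pi_i=o(1).
\]
Let $w$ be a flat section and $w_i=\Pi_iw$. From $\nabla_hw=-t(f\,dz+f^\dagger d\bar z)w$ we obtain
\begin{equation}\label{E:ODE}
\nabla_hw_i=t\,\alpha_i\,w_i+o(t)|w|.
\end{equation}

Choose a tangent vector $\epsilon$ at $z_0$ on which the $\alpha_i$ take distinct values, and number them so that $\alpha_1(\epsilon)>\dots>\alpha_m(\epsilon)$. Put $z_\pm=z_0\pm\epsilon$. Take $\epsilon$ small, and then a small disc $U$ around $z_0$. There is $c>0$ such that $\alpha_i-\alpha_{i+1}\ge c$ on the unit tangent vectors of all the segments $[z_-,z]$ and $[z,z_+]$ with $z\in U$.

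Let $F_i$ be the flat subbundle whose fibre at $z_-$ is $\bigoplus_{j\le i}\operatorname{Im}\Pi_j$. For a non-zero flat section $w$ of $F_i$ consider, along $[z_-,z]$, the function
\[
\kappa=\sum_{j>i}|w_j|^2\Big/\sum_{j\le i}|w_j|^2.
\]
It vanishes at $z_-$. As long as $\kappa\le1$, equation~\eqref{E:ODE} gives $\kappa'\le-2ct\kappa+o(t)$. Hence $\kappa=o(1)$ on the whole segment. In other words $w_j=o(1)|w|$ on $U$ for $j>i$.

Similarly, let $F^i$ be the flat subbundle whose fibre at $z_+$ is $\bigoplus_{j\ge i}\operatorname{Im}\Pi_j$. Moving from $z_+$ to $z$, we see that its sections satisfy $w_j=o(1)|w|$ on $U$ for $j<i$.

Put $W_i=F_i\cap F^i$. It is flat of rank at least $n_i$, and its sections satisfy $w-\Pi_iw=o(1)|w|$ on $U$. This implies (1). Together with \eqref{E:ODE} it implies (2).
\end{proof}

\subsection{}\label{ss:limit} Let $\rho_\nu\in M$ and $t_\nu\to+\infty$ be such that $t_\nu^{-1}\cdot\beta(\rho_\nu)$ converges to some $b\in\kB$. Fix a non-principal ultrafilter on the indices and denote by $\lim$ the limit along it.

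The complex sequences $c=(c_\nu)$ with $|c_\nu|^{1/t_\nu}$ bounded form a ring. Its quotient by the sequences with $\lim|c_\nu|^{1/t_\nu}=0$ is a valued field $K$, with $|c|=\lim|c_\nu|^{1/t_\nu}$. By \eqref{E:R upper}, evaluation at the $\rho_\nu$ defines a ring homomorphism
\[
\mathrm{ev}:\C[M]\to K.
\]

\begin{prop}\label{P:limit}
There is a representation $V$ of $\pi$ of dimension $n$ over $K$, with character $\gamma\mapsto\mathrm{ev}(\tr\rho(\gamma))$, which carries a harmonic norm of spectrum $b$.
\end{prop}
\begin{proof}
Consider the sequences $w=(w_\nu)$, where $w_\nu$ is a flat section on $\widetilde X$ of the bundle of $\rho_\nu$, such that $|w_\nu(x)|_h^{1/t_\nu}$ is bounded. Put $\|w\|_x=\lim|w_\nu(x)|_h^{1/t_\nu}$. By \eqref{E:Simpson}, neither the boundedness nor the vanishing of $\|w\|_x$ depends on $x$. Let $V$ be the quotient by the sequences of norm zero. Using orthonormal frames at one point, we see that $V$ is a representation of dimension $n$ with the stated character. Condition (1) of Definition~\ref{D:harmonic norm} is clear.

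Let $Z$ consist of $P$ and of the finitely many points where the number of distinct roots of $b$ is not maximal. Near a point $z_0$ not above $Z$, the roots of $b$ are holomorphic forms $\lambda_i\,dz$ of constant multiplicities. By \eqref{E:Simpson} we can apply Proposition~\ref{P:splitting}. In each $W_i$ choose a flat basis which is orthonormal at $z_0$, and let $e_{1,\nu},\dots,e_{n,\nu}$ be the union of these bases. If $e_{a,\nu}$ lies in $W_i$, put $\psi_a(x)=\int_{z_0}^x\alpha_i$. The proposition gives
\[
\log\Big|\sum_ac_ae_{a,\nu}(x)\Big|_h=\max_a\big(\log|c_a|+t_\nu\psi_a(x)\big)+o(t_\nu),
\]
uniformly for $x\in U$ and $c\in\C^n-\{0\}$. In the limit this is condition (2). Since $\partial\psi_a=-\lambda_i\,dz$, the spectrum is $b$.

Finally $\beta(\rho_\nu)$ has a fixed value at $p_j$, so every $b_i$ vanishes at $p_j$ as a section of $K_X(P)^{\otimes i}$. The roots of $b$ are therefore $O(|z|^{1/n-1})\,dz$ near $P$. They are bounded near the other points of $Z$. This is condition (3).
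\end{proof}

\section{Some computations}\label{S:computations}

In this section $M$ is indivisible or twisted, and we write $d=2\delta$. We construct a class in $H^2(M,\Q)$ and integrate its $\delta$-th power on two kinds of tori.

\subsection{} A simplex $\sigma$ of $D$ of dimension $d-1$ corresponds to a point of $\ov Y$ where $d$ boundary components $z_1=0,\dots,z_d=0$ meet. Its \emph{corner torus} is
\[
T_\sigma=\{|z_1|=\varepsilon_1,\dots,|z_d|=\varepsilon_d\}\subset M,
\]
for small $\varepsilon_i>0$. It is well defined up to isotopy.

\begin{defin}
A class $e\in H^2(M,\Q)$ is \emph{principal} if
\[
\int_F\frac{e^\delta}{\delta!}=\pm1\qquad\text{and}\qquad\int_{T_\sigma}\frac{e^\delta}{\delta!}\in\ZZ
\]
for the general fibre $F$ of the Hitchin map and for every corner torus.
\end{defin}

If $e|_{T_\sigma}$ is integral, the second integral is the Pfaffian of an integral matrix. So the second condition holds in that case.

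For the first condition we use the following classical facts. Let $C$ be a smooth connected curve of genus $\delta$. Let $L$ be a Poincar\'e bundle on $\Pic^a(C)\times C$, trivial along some point of $C$. Then $\Theta=-c_1(\RG(C,L))$ is the theta class, and $\int\Theta^\delta=\delta!$. For a finite subscheme $C'\subset C$, the line bundle $\det H^0(C',L)$ on $\Pic^a(C)$ has zero first Chern class.

\subsection{} We begin with the indivisible case. The spectral correspondence used in the proof is standard \cite{BNR,DDP}.

\begin{prop}\label{P:indivisible}
If $M$ is indivisible, then $\beta(M)$ is an affine subspace of dimension $\delta$ and $M$ has a principal class.
\end{prop}
\begin{proof}
We deform the residues. By the residue theorem $\xi=(\xi_{ji})$ lies in the hyperplane $\sum m_{ji}\xi_{ji}=0$. Take a general line $\xi(s)$ in this hyperplane with $\xi(0)=\xi$. For small $s\neq0$ the $\xi_{ji}(s)$ attached to each puncture are distinct. Moreover, by indivisibility,
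\begin{equation}\label{E:generic residues}
\sum m'_{ji}\,\xi_{ji}(s)\ne0\quad\text{for all integer vectors }0\le m'\le m,\ m'\neq0,m.
\end{equation}

Let $\kM$ be the moduli space of stable parabolic Higgs bundles as in Theorem~\ref{T:NAH}, with residues $\xi(s)$ for $s$ in a small disc. There are no strictly semistable objects, so we may perturb the weights to make them rational and distinct. The Hitchin map $\kM\to\kB\times\{s\text{-disc}\}$ is proper~\cite{Yo}. The space $\kM$ is smooth over the disc, of relative dimension $d$. Indeed, by Serre duality the obstruction space at a stable object is a line, and the obstruction is the sum of the traces of the residues.

Let $\chi=\chi(X,E)$ and choose integers $c_{ji}$ with $\sum c_{ji}m_{ji}=\chi$. The scalar automorphisms of $E$ act trivially on the line
\[
\det\RG(X,E)^{-1}\otimes\bigotimes_{j,i}(\det\Gr_{ji})^{\otimes c_{ji}}.
\]
So these lines form a line bundle on $\kM$. Let $e$ be its first Chern class. It is integral, so we only have to study the Hitchin map.

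\vspace{0.1in}

Suppose first that $s\ne0$. The flags are then determined by the residues, which are semisimple. Blow up the total space of $K_X(P)$ at the points $(p_j,\xi_{ji}(s))$, and remove the strict transforms of the fibres over $P$. We obtain a surface $\Sigma$, given near $p_j$ by
\[
zw=\prod_i(y-\xi_{ji}(s)).
\]
It has trivial canonical bundle. Let $\kA_s$ be the set of $b\in\kB$ whose spectral curve meets the fibre over $p_j$ in the divisor $\sum_im_{ji}[\xi_{ji}(s)]$ and has multiplicity at least $m_{ji}$ at these points. It is an affine subspace, and it contains the image of $\kM_s$.

For $b\in\kA_s$ the strict transform $C_b$ of the spectral curve is a compact curve in $\Sigma$. It is integral, because the residue theorem for the trace of a proper factor of $b$ would contradict \eqref{E:generic residues}. Its arithmetic genus is
\[
n^2(g-1)+1+k\binom n2-\sum_{j,i}\binom{m_{ji}}2=\delta.
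\]
The residue at $p_j$ is semisimple exactly when $w$ acts on $E$. Hence the fibre of $\kM_s$ over $b$ consists of the rank one torsion free sheaves of a fixed degree on $C_b$. It is non-empty of dimension $\delta$ by~\cite{AIK}. So $\kM_s\to\kA_s$ is onto and $\dim\kA_s=\delta$.

The tangent space of $\kA_s$ at $b$ injects into the sections of the normal bundle of $C_b$, which is $\omega_{C_b}$. Both spaces have dimension $\delta$. The canonical system of an integral Gorenstein curve of positive genus has no base point. So $\kA_s$ has none on $\Sigma$, and the general $C_b$ is smooth by Bertini's theorem. The general fibre is thus some $\Pic^a(C_b)$. On it, $\Gr_{ji}$ is the space of sections of $L$ on the intersection of $C_b$ with an exceptional curve. Hence $e$ restricts to $\Theta$.

\vspace{0.1in}

Now let $s\to0$. The $\kA_s$ depend algebraically on $s$, so their limit $\kA_0\subseteq\kB$ is empty or is an affine subspace of dimension $\delta$. As $\kM$ is smooth over the disc, $\beta(M)\subseteq\kA_0$. As the Hitchin map of $\kM$ is proper, $\beta(M)=\kA_0$. The $\kA_s$ form a bundle of affine spaces over the disc. A regular value of $\kM_0\to\kA_0$ is a regular value of the map from $\kM$ to this bundle. By Ehresmann's theorem $\int_Fe^\delta=\delta!$ for $s=0$ as well.
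\end{proof}

\subsection{} In the twisted case the natural class has denominator $n$, and we have to look at the corners more closely.

\begin{prop}\label{P:twisted}
If $M$ is twisted, then $\beta(M)$ is a linear subspace of dimension $\delta$ and $M$ has a principal class.
\end{prop}
\begin{proof}
Here $\beta(M)=\bigoplus_iH^0(X,K_X^{\otimes i})$, and the general fibre is a component of the Picard group of a smooth spectral curve of genus $\delta$ \cite{BNR}. Let $\EE$ be a universal bundle on $M_\Dol\times X$. Fix $x\in X$ and put
\[
e:=\frac\chi n\,c_1(\EE_x)-c_1(\RG(X,\EE)),\qquad \chi=\chi(X,E).
\]
This class does not change when $\EE$ is tensored by a line bundle from the parameter space. So it restricts to $\Theta$ on $F$.

Write the points of $M$ as tuples $(A_1,B_1,\dots,A_g,B_g)$ up to conjugation. The tuples form a $\PGL_n$-bundle over $M$, which is topologically that of $\PP(\EE_x)$. By Riemann--Roch, $-e$ is the integral over $X$ of $\mathrm{ch}_2(\EE\otimes(\det\EE_x)^{-1/n})$. By Chern--Weil theory it is therefore represented by a non-zero multiple $\omega$ of the Atiyah--Bott--Goldman form \cite{AB,Go1}. This is an algebraic symplectic form on $M$.

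Since $g\ge2$ and every element of $\SL_n(\C)$ is a commutator, $A_1$ can be any invertible matrix. Let $M'$ be the variety of points of $M$ at which $A_1$ has distinct eigenvalues, with an ordering $x_1,\dots,x_n$ of them. It is a finite \'etale cover of a dense open subset of $M$.

Fix a corner and positive numbers $r_1,\dots,r_d$ which are linearly independent over $\Q$. Take $T=\{|z_i|=\varepsilon^{r_i}\}$ with $\varepsilon\to0$. On $T$ every non-zero rational function is dominated by one of its monomials. So $T$ avoids any given proper algebraic subset of $M$ for small $\varepsilon$. Let $T'$ be a component of the preimage of $T$ in $M'$. After a monomial change of coordinates, the determinant and the discriminant of $A_1$ are monomials times units. The Abhyankar--Jung theorem then shows that on $T'$
\[
x_i=z^{a_i}(c_i+o(1)),\qquad a_i\in\Q^d,\quad c_i\in\C^\times.
\]

Suppose that the $a_i$ are distinct. Then the $x_i$ have distinct absolute values, so $T'\to T$ is an isomorphism. On $M'$ the eigenlines reduce the $\PGL_n$-bundle to the diagonal torus. Hence this bundle is trivial on a dense Zariski open subset, and so on $T'$. It follows that $\EE_x|_T$ is a sum of $n$ copies of a line bundle. Thus $e|_T$ is integral.

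Suppose now that, say, $a_1=a_2$. Then $\lambda=d\log(x_1/x_2)$ is exact on $T'$. By Goldman's theorem~\cite{Go2}, the vector field $\mathfrak x$ on $M'$ defined by $\iota_{\mathfrak x}\omega=\lambda$ is a constant multiple of the generator of the $\C^\times$-action
\[
B_1\mapsto B_1\cdot\operatorname{diag}(s,s^{-1},1,\dots,1),
\]
written in an eigenbasis of $A_1$. This action fixes the $x_i$. It is non-trivial on each component of $M'$, because $\lambda\ne0$ there. On the component containing $T'$ choose a rational eigenfunction $f$ of non-zero weight. For a suitable constant $c$ the closed form
\[
\omega'=\omega-c\,d\log f\wedge\lambda
\]
satisfies $\iota_{\mathfrak x}\omega'=0$. So $\omega'^{\,\delta}=0$, and
\[
\omega^\delta=c\,\delta\;d\log f\wedge\lambda\wedge\omega'^{\,\delta-1}.
\]
For small $\varepsilon$ the function $f$ has no zero or pole on $T'$, so this form is exact on $T'$. Therefore $\int_Te^\delta=0$.
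\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\subsection{} Let $\Lambda\subset\C[M]$ be the ring generated over $\ZZ$ by the trace functions. It is countable, and we extend $f_1,\dots,f_l$ to an enumeration $f_1,f_2,\dots$ of it. Near infinity put
\[
q_j(\rho):=|f_j(\rho)|^{1/R(\rho)},\qquad \hat\beta(\rho):=R(\rho)^{-1}\cdot\beta(\rho).
\]
Each $q_j$ is bounded, since $f_j$ is a polynomial in $f_1,\dots,f_l$. The argument has four steps.

\vspace{0.1in}

Step 1: There are constants $0<c<C$ such that $c\le|\hat\beta|\le C$ near infinity.

Step 2: If $\rho_\nu$ and $\rho'_\nu$ tend to infinity and $q_j(\rho_\nu)-q_j(\rho'_\nu)\to0$ for every $j$, then $\hat\beta(\rho_\nu)-\hat\beta(\rho'_\nu)\to0$.

Step 3: The map $u$ factors through $v$ up to homotopy.

Step 4: If $M$ is indivisible or twisted, the pullback of a generator of $H^{d-1}(S,\ZZ)$ spans an infinite cyclic direct summand of $H^{d-1}(D,\ZZ)$.

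\subsection{\textit{Proof (of Step 1)}} The lower bound is \eqref{E:R upper}. Suppose that the upper bound fails along a sequence $\rho_\nu$ tending to infinity, and put $t_\nu=|\beta(\rho_\nu)|$. Then $R(\rho_\nu)/t_\nu\to0$. After passing to a subsequence, $t_\nu^{-1}\cdot\beta(\rho_\nu)$ converges to some $b$ with $|b|=1$.

In the field $K$ of Section~\ref{ss:limit} we have $|\mathrm{ev}(f)|\le1$ for all $f\in\C[M]$. By Proposition~\ref{P:limit} and Corollary~\ref{C:character}\,(2), $b$ is the polynomial $y^n$. This contradicts $|b|=1$.

\subsection{\textit{Proof (of Step 2)}} By Step 1 we may assume that $\hat\beta(\rho_\nu)\to b$ and $\hat\beta(\rho'_\nu)\to b'$, and we must show that $b=b'$. Apply Proposition~\ref{P:limit} with $t_\nu=R(\rho_\nu)$, and again with $t'_\nu=R(\rho'_\nu)$. We get representations $V$ over $K$ and $V'$ over $K'$, with harmonic norms of spectra $b$ and $b'$.

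The hypothesis says that $|\mathrm{ev}(f)|=|\mathrm{ev}'(f)|$ for all $f\in\Lambda$. So the two evaluations have the same kernel in $\Lambda$. They also induce the same absolute value on the fraction field $K_0$ of the quotient. Embed $K$ and $K'$ over $K_0$ in a valued field $K''$. Then $V\otimes K''$ and $V'\otimes K''$ have the same character. By Corollary~\ref{C:character}\,(1), $b=b'$ outside a finite subset of $X$, and hence everywhere.

\subsection{\textit{Proof (of Step 3)}} Let $p:\kB\to\kA_\infty$ be the graded projection of Lemma~\ref{L:projection}. By that lemma and Step 1, $p\hat\beta$ stays in a compact subset of $\kA_\infty-\{0\}$ near infinity. Put
\[
u':=p\hat\beta/\|p\hat\beta\|.
\]
The affine isomorphism $p:\kA\to\kA_\infty$ identifies $S$ with the unit sphere of $\kA_\infty$. Under this identification $u$ is homotopic near infinity to $p\beta/\|p\beta\|$. The latter is homotopic to $u'$ through the normalizations of $R^{-s}\cdot p\beta$, for $0\le s\le1$. So we may work with $u'$.

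By Step 2 there is an integer $J\ge1$ with the following property:
\begin{equation}\label{E:uniform}
\left.\begin{array}{l}R(\rho)\ge J,\quad R(\rho')\ge J\\[2pt] |q_j(\rho)-q_j(\rho')|\le1/J\ \text{ for }j\le J\end{array}\right\}\ \Longrightarrow\ \|u'(\rho)-u'(\rho')\|\le\frac12.
\end{equation}
Indeed, a counterexample for each $J$ would give two sequences contradicting Step 2.

Choose an integer $m$ with $\exp(-m)<1/(4J)$. For $j\le J$ put
\[
R_j:=\log\max\big(1,|f_j|\exp(mR)\big)=\log\max_\mu\big(1,|f_j\mu|\big),
\]
where $\mu$ runs over the monomials of degree at most $m$ in $f_1,\dots,f_l$. By Lemma~\ref{L:log max} there is a good compactification on which
\[
R=\sum_ia_i\tau_i+O(1),\qquad R_j=\sum_ia_{ji}\tau_i+O(1)\quad(j\le J).
\]
All the $a_i$ are positive, since $R$ is proper on $Y$. In barycentric coordinates $(x_i)$ we can thus define continuous functions on $D$ by
\[
Q_j(x):=\exp\Big(\frac{\sum_ia_{ji}x_i}{\sum_ia_ix_i}-m\Big).
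\]
We have $\max(q_j,\exp(-m))=\exp(R_j/R-m)$, and this differs from $Q_j\circ v$ by a function tending to $0$ at infinity. So there is a neighbourhood of infinity $N$ on which $R\ge J$ and
\[
|q_j-Q_j\circ v|<1/(3J)\qquad(j\le J).
\]

Cover $D$ by finitely many non-empty open sets $U_\alpha$ on which each $Q_j$ varies by less than $1/(3J)$. Let $(\chi_\alpha)$ be a subordinate partition of unity. Since $v(N)$ is dense, we can choose $\rho_\alpha\in N$ with $v(\rho_\alpha)\in U_\alpha$. Define
\[
\Phi:=\sum_\alpha\chi_\alpha\,u'(\rho_\alpha):D\to\kA_\infty.
\]
If $\rho\in N$ and $v(\rho)\in U_\alpha$, then \eqref{E:uniform} applies to $\rho$ and $\rho_\alpha$. Hence $\|\Phi\circ v-u'\|\le1/2$ on $N$. By density $\|\Phi\|\ge1/2$ on $D$, and we set $\varphi:=\Phi/\|\Phi\|$. The segment from $u'(\rho)$ to $\Phi(v(\rho))$ avoids $0$, so $u'$ and $\varphi\circ v$ are homotopic on $N$.

\subsection{\textit{Proof (of Step 4)}} By Propositions~\ref{P:indivisible} and~\ref{P:twisted}, $S$ has dimension $d-1$ and $M$ has a principal class $e$. Let $N$ be the complement of a compact subset of $M$, chosen so that $u$ and $\varphi\circ v$ are homotopic on $N$. Let $\partial:H^{d-1}(N,\ZZ)\to H^d_c(M,\ZZ)$ be the connecting map. Define a homomorphism
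\[
I:H^{d-1}(N,\ZZ)\to\Q,\qquad I(a):=\int_M\partial a\cup\frac{e^\delta}{\delta!}.
\]

Let $[S]$ generate $H^{d-1}(S,\ZZ)$. Then $\partial u^*[S]$ is the pullback of a generator of $H^d_c(\kA,\ZZ)$ by the proper map $\beta$. It is Poincar\'e dual to $\pm F$. Hence
\[
I(v^*\varphi^*[S])=I(u^*[S])=\pm1.
\]

The complex $D$ has dimension at most $d-1$. So $H^{d-1}(D,\ZZ)$ is generated by the cocycles $\sigma^*$ dual to its simplices of dimension $d-1$. We may take $\tau_i=-\log|z_i|$ near the corners. The map $(\tau_i)$ from $M$ to the cone over $D$ is proper. Over a point deep in the interior of the cone over $\sigma$, it is a submersion with fibre $T_\sigma$. Thus $\partial v^*\sigma^*$ is Poincar\'e dual to $\pm T_\sigma$, and $I(v^*\sigma^*)\in\ZZ$.

We conclude that $I\circ v^*$ is a homomorphism $H^{d-1}(D,\ZZ)\to\ZZ$ which sends $\varphi^*[S]$ to $\pm1$. This proves Step 4.

\subsection{End of the proofs}

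\begin{proof}[Proof of Theorem~\ref{T:factor}]
Step 3 gives $\varphi$ for one good compactification, and by Section~\ref{ss:dual complex} this suffices. In case (B) we use a Hitchin section, as is done in rank two in~\cite{HS}. It consists of stable Higgs bundles, so it lifts to a proper map $s:\kA\to Y$ with $\beta\circ s=\mathrm{id}$. The restriction of $v\circ s$ to a large sphere is a right homotopy inverse of $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:degree}]
Statement (1) is contained in Propositions~\ref{P:indivisible} and~\ref{P:twisted}. The group $H_{d-1}(D,\ZZ)$ is free, because $\dim D\le d-1$. It has rank one by Theorem~\ref{T:known}\,(1). By Step 4, $\varphi^*[S]$ generates $H^{d-1}(D,\ZZ)$ modulo torsion. So it takes the value $\pm1$ on a generator of $H_{d-1}(D,\ZZ)$. The other reduced rational homology groups vanish on both sides.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:weak} and Theorem~\ref{T:PW}]
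If the conjecture holds, then $D$ is homotopy equivalent to $S$, a sphere of dimension $d-1$. Conversely, suppose that $D$ is homotopy equivalent to $S^{d-1}$. Then $\varphi$ is a map of degree $\pm1$ between spheres, and it is a homotopy equivalence by Hopf's theorem. A very generic variety is indivisible, and it satisfies this hypothesis by Theorem~\ref{T:known}\,(2).
\end{proof}

\appendix
\section{}

\begin{lemma}\label{L:elimination}
Let $V$ be a vector space of dimension $n$ over a valued field. Consider two families of norms on $V$, indexed by a disc, given as in Definition~\ref{D:harmonic norm}\,\textup{(2)} by $(e_a,\psi_a)$ and $(e'_c,\psi'_c)$. Let $s_r(x)$ be the operator norm of the identity of $\Lambda^rV$ from the first norm to the second. If $s_1,\dots,s_n$ are constant, then the forms $d\psi_a$ and $d\psi'_c$ agree up to a permutation.
\end{lemma}
\begin{proof}
We use Gaussian elimination and induction on $n$. Write $e_a=\sum_cg_{ca}e'_c$ and put
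\[
w_{ca}(x)=|g_{ca}|\exp(\psi'_c(x)-\psi_a(x)).
\]
Then $s_1=\max w_{ca}$. In the same way, $s_r$ is the maximum of the $r\times r$ minors of $g$ with the corresponding weights.

After renumbering, $w_{11}$ attains the maximum at the centre of the disc. The harmonic function $\log w_{11}$ is bounded above by the constant $\log s_1$, so it equals this constant. Hence $d\psi'_1=d\psi_1$, and $w_{11}\ge w_{ca}$ on the whole disc. These inequalities show that the substitutions
\[
e_a\mapsto e_a-\frac{g_{1a}}{g_{11}}e_1\quad(a>1),\qquad e'_1\mapsto e'_1+\sum_{c>1}\frac{g_{c1}}{g_{11}}e'_c
\]
give splitting bases with the same functions.

In the new bases $g$ is block diagonal, with blocks of sizes $1$ and $n-1$. Let $\tilde s_r$ be the operator norms for the second block. Since $\tilde s_r\le\tilde s_1\tilde s_{r-1}\le s_1\tilde s_{r-1}$, we have
\[
s_r=\max(s_1\tilde s_{r-1},\tilde s_r)=s_1\tilde s_{r-1}.
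\]
So all the $\tilde s_r$ are constant, and the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{L:projection}
Let $\kA\subseteq\kB$ be an affine subspace. There are a graded subspace $\kA_\infty\subseteq\kB$ and a graded projection $p:\kB\to\kA_\infty$ such that $p|_\kA$ is an affine isomorphism and $|b|\le C(1+|pb|)$ for all $b\in\kA$.
\end{lemma}
\begin{proof}
Let $\kA'$ be the vector space parallel to $\kA$. Let $\kA_{\infty,i}\subseteq\kB_i$ consist of the $i$-th components of those $b\in\kA'$ for which $b_1=\dots=b_{i-1}=0$. Choose projections $\kB_i\to\kA_{\infty,i}$ and let $p$ be their sum.

Suppose that $b\in\kA'$ and $(pb)_j=0$ for $j\le i$. By induction on $j$ we get $b_j=0$ for $j\le i$. So $p|_{\kA'}$ is injective, and it is bijective because the dimensions agree. It also follows that on $\kA$ the component $b_i$ is an affine function of $(pb)_1,\dots,(pb)_i$. This gives $\|b_i\|\le C(1+|pb|)^i$.
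\end{proof}

\end{document}
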